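# Approximate local list decoding at polynomial rate and at capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dikstein, Hopkins, Impagliazzo and Pitassi constructed constant-rate binary codes that are approximately locally list decodable from a 1/2−ε fraction of errors. Their rate is exp(−O(ε⁻³)) and their decoder makes (log N)^{exp(O(ε⁻³))} queries. We obtain rate poly(ε), list size 4/ε² and Õ(log N)·poly(1/ε) queries, for every N and ε. Each codeword bit is computable in time polylog(N/ε). This removes the restriction ε ≥ 2^{−o(√n)} from their hardness amplification theorems. Over constant alphabets we reach list-decoding capacity with polylogarithmic query complexity.

## 1. Results

Write dist for normalized Hamming distance. A local list decoder for a code $C:\{0,1\}^N\to\Sigma^{N'}$ has oracle access to a word $y$ and a random string $r$. It computes functions $G_1,\dots,G_L:[N]\to\{0,1\}$. The code is *δ-approximately locally list decodable from a ρ fraction of errors* if
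$$\operatorname{dist}(y,C(f))\le\rho\quad\Longrightarrow\quad \Pr_r\big[\min_j\operatorname{dist}(G_j,f)\le\delta\big]\ge 3/4 .$$
Queries and decoding time refer to one evaluation $G_j(x)$. Encoding time refers to computing one symbol of $C(f)$ with oracle access to $f$. In *list recovery*, each position of $y$ holds a set of $\ell$ symbols, and an error is a position whose set misses the true symbol.

### Previous work

The best known locally encodable binary codes of this kind are due to Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP]. They improve on the polynomial-length codes of [IJKW]. The table takes δ constant.

| | Rate | Queries | List size | Encoding time |
|---|---|---|---|---|
| [DHIP, Thm 1.1, Cor. 4.2] | poly(ε/log N) | poly(log N/ε) | Õ(ε⁻²) | poly(log N/ε) |
| [DHIP, Thm 1.2] | exp(−O(ε⁻³)) | (log N)^{exp(O(ε⁻³))} | Õ(ε⁻²) | (log N)^{exp(O(ε⁻³))} |
| [DHIP, Cor. A.2] | 2^{−O(log²(1/ε))}/polylog N | polylog(N/ε)/ε² | Õ(ε⁻²) | polylog(N/ε) |
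| **Theorem 1** | poly(ε) | Õ(log N)·poly(1/ε) | 4ε⁻² | polylog(N/ε) |

For exact local list decoding at capacity, Kopparty, Ron-Zewi, Saraf and Wootters [KRSW], improving on [HRW], obtain $\exp(\tilde O(\log^{3/4}N))$ queries with growing list size. They also obtain $N^{0.01}$ queries with constant list size. The codes of [DHIP, Cor. 1.3] need only $\exp(O(\sqrt{\log N\log\log N}))$ queries, but have rate exp(−O(ε⁻³)).

### New results

**Theorem 1.** For all $N\ge16$ and $\varepsilon,\delta\in(0,1/2)$ there is an explicit binary linear code on $N$ message bits that is δ-approximately locally list decodable from a $1/2-\varepsilon$ fraction of errors, with:

1. block length a power of two, at most $N\cdot\mathrm{poly}(1/(\varepsilon\delta))$;
2. list size at most $4/\varepsilon^2$;
3. $\log N\cdot\mathrm{poly}(\log\log N,1/\varepsilon,1/\delta)$ queries;
4. encoding time $\mathrm{poly}(\log N,\log(1/\varepsilon),1/\delta)$;
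5. decoding time $\mathrm{poly}(\log N,1/\varepsilon,1/\delta)$, attained by uniform oracle circuits of depth $\mathrm{poly}(\log\log N,\log(1/(\varepsilon\delta)))$.

All exponents are absolute constants. The query complexity is within a factor poly(log log N), for fixed ε and δ, of the lower bound proved for direct product codes in [DHIP, Thm 7.1]. We do not optimize exponents. In particular, we do not match the ε⁻² query dependence of [DHIP, Cor. A.2] or the exponents in their depth bounds.

Reading messages and codewords as truth tables gives the following at once.

**Corollary 2.** Every $f:\{0,1\}^n\to\{0,1\}$ can be mapped to a Boolean function $F$ on $n+O(\log(1/(\varepsilon\delta)))$ bits, computable in time $\mathrm{poly}(n,\log(1/\varepsilon),1/\delta)$ with oracle $f$, with the following property. Given a size-$S$ circuit that computes $F$ on a $1/2+\varepsilon$ fraction of inputs, a randomized algorithm running in time $\mathrm{poly}(S,n,1/\varepsilon,1/\delta)$ outputs at most $4/\varepsilon^2$ circuits of size $S\cdot\mathrm{poly}(n/(\varepsilon\delta))$. With probability at least $3/4$, one of them computes $f$ on a $1-\delta$ fraction of inputs.

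Thus $F\in \mathrm P^f$ even when $\varepsilon=2^{-\Theta(n)}$ and $\delta=1/\mathrm{poly}(n)$. Theorems 1.5 and 1.6 of [DHIP] require $\varepsilon\ge2^{-o(\sqrt n)}$, and that paper asks whether this can be removed.

**Theorem 3.** Fix $R,\gamma,\delta>0$ with $R+\gamma<1$, and fix $\ell\ge1$. For all large $N$ there is an explicit $\mathbb F_2$-linear code of rate at least $R$, over a constant alphabet, that is δ-approximately locally list recoverable from input lists of size $\ell$ and a $1-R-\gamma$ fraction of errors. The output list size is constant. The decoder makes $O(\log^cN)$ queries for an absolute constant $c$. Encoding and decoding take time polylog $N$.

**Corollary 4.**

(a) For fixed $R,\gamma,\ell$ there is an explicit infinite family of rate-$R$ codes that are *exactly* locally list recoverable from a $1-R-\gamma$ fraction of errors. The alphabet and list size are constant, and the query complexity is $\exp(O(\sqrt{\log N\log\log N}))$.

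(b) For fixed ε and δ there are binary codes of rate $\Omega(\varepsilon^3)$ that are δ-approximately locally list decodable from a $1/2-\varepsilon$ fraction of errors, with constant list size and $O_{\varepsilon,\delta}(\log^cN)$ queries.

### Ideas and credit

From [DHIP] we take the strategy of propagating a choice of local candidate along an explicitly routed path, and of randomizing the route by a group action. We also use the reduction to list recovery of Guruswami and Indyk [GI] and the expander transformation of Alon, Edmonds and Luby [AEL]. There are four new ingredients.

- An elementary geometry built from square-zero matrices, inspired by the coset complexes of [KO]. One field controls sampling quality, and a much smaller field controls the rate.
- A voting step that stops errors from accumulating. It replaces the list separation of [DHIP], which causes their exponential loss, and their fault-tolerant routing.
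- A divide-and-conquer inner code with polynomial length and polylogarithmic locality.
- A linear-programming decoder that needs only eight partitions of the message. Its initial advice, a guess on a few random lines, follows the tensor decoders of [GGR, HRW].

## 2. Known tools

**Fact A (expanders; powers of the graphs of [GG]).** Let $M$ be a perfect square and $\lambda\in(0,1/2)$. There are permutations $\pi_1,\dots,\pi_d$ of $[M]$, with $d=\lambda^{-\Theta(1)}$ a power of two, such that every $\varphi:[M]\to[0,1]$ satisfies
$$\Pr_v\big[\,|\mathbb E_i\varphi(\pi_iv)-\mathbb E\varphi|>\zeta\,\big]\le\lambda^2/\zeta^2 .$$
The same holds for their inverses. Each $\pi_i^{\pm1}$ is a product of $O(\log(1/\lambda))$ explicit affine maps of $(\mathbb Z/\sqrt M)^2$.

**Fact B (samplers [Z, GUV]).** For all $h$ and $\zeta,\beta\in(0,1/2)$ there is a map Samp from seeds of $O(h+\log(1/(\beta\zeta)))$ bits to sequences of $k$ points of $\{0,1\}^h$ with the following property. For every $\varphi:\{0,1\}^h\to[0,1]$, the sample mean is within $\zeta$ of $\mathbb E\varphi$ except with probability $\beta$. Both $k$ and the time to compute Samp are $\mathrm{poly}(h,1/\zeta,\log(1/\beta))$.

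**Fact C (concatenated Reed–Solomon codes [S, GS]).** For all $K$ and ε there is a binary linear code of dimension $K$ and distance at least $1/2-\varepsilon^2/4$. Its length is a power of two, at most $K\,\mathrm{poly}(1/\varepsilon)$. Each bit is computable in time $\mathrm{poly}(K,\log(1/\varepsilon))$. All codewords within distance $(1-\varepsilon)/2$ of a given word can be found in time $\mathrm{poly}(K/\varepsilon)$ and depth $\mathrm{polylog}(K/\varepsilon)$.

To get exactly this form, take an outer Reed–Solomon code of rate $c\varepsilon^4$ and an inner code of distance at least $1/2-\varepsilon^2/16$. The inner code is Hadamard if $K\le1/\varepsilon$. Otherwise it is a Gilbert–Varshamov code found in time poly($K$). Decode the inner blocks exhaustively and apply Sudan's algorithm. Its parallel implementation is also used in [DHIP, App. A].

A code is *$(\rho,\ell,L)$-list recoverable* if, for any input lists of size $\ell$, at most $L$ codewords have error fraction at most ρ.

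**Fact D ([KRSW, §6]).** For fixed $R,\gamma,\ell$ there is a constant $L$ such that, for every large message length, some $\mathbb F_2$-linear code over a fixed constant alphabet has rate at least $R$ and is $(1-R-\gamma,\ell,L)$-list recoverable. Construction, encoding and list recovery take polynomial time.

To cover every large length, concatenate two high-rate folded Reed–Solomon codes with a short linear code found by exhaustive search, and apply [AEL]. Each ingredient exists at every large length up to negligible padding.

**Fact E ([KMRS]).** For every $R<1$ there is an explicit infinite family of binary linear codes of rate at least $R$ that are locally decodable from a constant fraction of errors with $\exp(O(\sqrt{\log N\log\log N}))$ queries.

The global decoders in Facts C and D may be randomized. We repeat them until their total failure probability is negligible, and treat them as exact.

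## 3. The geometry

### 3.1 Webs

Let $q$ be a power of two. Let $\mathfrak s$ be the 8-dimensional space of traceless $3\times3$ matrices over $\mathbb F_q$. A *type* is a subspace $P\subset\mathbb F_q^3$ of dimension 1 or 2. Two types are *incident* if one properly contains the other. Put
$$N_P=\{X:\operatorname{im}X\subseteq P\subseteq\ker X\}\subset\mathfrak s .$$
Then $\dim N_P=2$, and $XX'=0$ for all $X,X'\in N_P$. As $P'$ ranges over the $q+1$ types incident to $P$, the space $N_P\cap N_{P'}$ ranges over the $q+1$ one-dimensional subspaces of $N_P$.

Let $b_1,\dots,b_8$ be the six matrix units $E_{ij}$ with $i\ne j$, together with $(e_1+e_2)(e_1+e_2)^{\top}$ and $(e_2+e_3)(e_2+e_3)^{\top}$. In characteristic two they form a basis of $\mathfrak s$. Moreover $b_k\in N_{B_k}$, where $B_k=\operatorname{im}b_k$ is one-dimensional.

A *web* over $\mathbb F_q$ consists of a finite set $V$, an $\mathbb F_q$-space $D$, and a permutation $v\mapsto m\cdot v$ of $V$ for each $m\in\bigcup_PN_P\otimes D$. For each $P$, these permutations must form a free action of the additive group $N_P\otimes D$. We use the following terms.

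- A *move of type $P$* is an element of $N_P\otimes D$.
- A *cell* is a type $P$ together with an orbit of $N_P\otimes D$. Its *side* is $\dim P$.
- A *hinge* is an incident pair $\{P,P'\}$ together with an orbit of $(N_P\cap N_{P'})\otimes D$. It joins the cells of types $P$ and $P'$ that contain it.
- A *random neighbour* of a cell $u$ is the other cell of a uniformly random hinge of $u$.

A *routing of length $t$* is a randomized algorithm that, given $v\in V$, outputs cells $u_0,\dots,u_t$ and hinges $w_1,\dots,w_t$. Here $w_i$ joins $u_{i-1}$ to $u_i$, and $v\in u_t$. We require:

- **(R1)** $u_0$ has side 1 and depends only on the random string.
- **(R2)** If $v$ is uniform, each $w_i$ is uniform among all hinges.
- **(R3)** If $v$ is uniform, then conditioned on the whole route, $v$ is uniform in $u_t$.

### 3.2 Two webs

The *flat web* has $V=\mathfrak s\otimes D$, for any $D$, and moves act by translation.

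For the *main web*, take $D=\mathfrak s^4$ and $\mathcal R=\mathbb F_q[T]/(T^n-1)$. Regard $\mathfrak s\otimes\mathfrak s$ as a space of $9\times9$ matrices via the Kronecker product. Put
$$V=(\mathfrak s\otimes\mathfrak s)^4\times\mathcal R^{9\times9},\qquad |V|=q^{256+81n}.$$
For $m=(m_1,m_2,m_3,m_4)\in(\mathfrak s\otimes\mathfrak s)^4$ define
$$m\cdot(z,Y)=\big(z+m,\ \ Y+(m_1+m_2T+m_3T^{-1})Y+m_4\big).\tag{1}$$

Suppose $W\subset\mathfrak s\otimes\mathfrak s$ is a subspace in which all products vanish. Then $m\cdot(m'\cdot v)=(m+m')\cdot v$ for $m,m'\in W^4$. This action of $W^4$ is free because of the $z$-coordinate. Each orbit has exactly one point whose $z$-coordinate lies in a fixed complement of $W^4$. So orbits, and points within them, are indexed by linear algebra. We always use these base points.

Taking $W=N_P\otimes\mathfrak s$ gives the main web. Taking $W=\mathfrak s\otimes N_B$, for a type $B$, gives another partition of $V$, whose parts we call *$B$-blocks*. Cells and blocks have $q^{64}$ points.

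**Lemma 5.** The flat web has a routing of length $O(1)$. The main web has a routing of length $O(n)$. Both are computable in time $\mathrm{poly}(\log|V|)$ and depth $\mathrm{poly}(\log\log|V|,\log q)$.

*Proof.* We first join any two points by a word of moves with one-dimensional types. In the flat web, write their difference as $\sum_kb_k\otimes d_k$. This gives eight moves. In the main web, the same eight moves correct the $z$-coordinate. It remains to add an arbitrary matrix to $Y$ without changing $z$.

Index rows and columns by $[3]^2$. Call two indices *opposite* if they differ in both coordinates. For opposite $c,b$, the matrix unit $E_{cb}$ lies in $N_{\langle e_i\rangle}\otimes\mathfrak s$ for some $i$. Hence single moves act on $Y$ as
$$e_{cb}(x):Y\mapsto(I+xE_{cb})Y\quad(x\in\{1,T,T^{-1}\}),$$
$$\mathrm{add}_{cb}(x):Y\mapsto Y+xE_{cb}\quad(x\in\mathbb F_q).$$
On the coordinates $c,b$, the product $\omega(x)=e_{cb}(x)e_{bc}(x^{-1})e_{cb}(x)$ has matrix $\left(\begin{smallmatrix}0&x\\x^{-1}&0\end{smallmatrix}\right)$. So $H=\omega(T)\omega(1)$ has matrix $\operatorname{diag}(T,T^{-1})$ there, and
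$$\mathrm{add}_{cb}(x_0+Tx)=\mathrm{add}_{cb}(x_0)\,H\,\mathrm{add}_{cb}(x)\,H^{-1}.$$
By Horner's rule, $\mathrm{add}_{cb}(x)$ takes $O(n)$ moves for every $x\in\mathcal R$.

For arbitrary indices $a,b$, choose $c$ opposite to both. The commutator of $e_{ac}(1)$ and $\mathrm{add}_{cb}(x)$ adds $xE_{ab}$ to $Y$. As a commutator, it fixes $z$. Doing this for all 81 entries completes the word. Allowing zero moves, its sequence of types $Q_1,\dots,Q_s$ does not depend on the endpoints.

Let $x_0,\dots,x_s$ be the points visited, and suppose $x_0,x_s$ are independent and uniform. The word is determined by the shift of $z$ and the matrix added to $Y$. For fixed $x_0$, this pair is a bijective function of $x_s$. Hence the word is independent of $x_0$, and each $x_i$ is uniform. The same holds in the flat web.

Set $Q_0=Q_{s+1}=\langle e_1\rangle$. At each $x_i$, pass from its $Q_i$-cell to its $Q_{i+1}$-cell through a fixed two-dimensional type containing both, using the two hinges through $x_i$. This gives a route of length $2s+2$.

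Finally we symmetrize. For $g\in GL_3(\mathbb F_q)$, let $\sigma_g$ conjugate the first tensor factor by $g$. In the main web this means conjugating $Y$ and all components of $z$ by $g\otimes I$. By (1), $\sigma_g$ maps $P$-cells to $gP$-cells and hinges to hinges.

Given $v$, choose $g$ and $x_0$ uniformly, and choose $v'$ uniformly in the $g\langle e_1\rangle$-cell of $v$. Route from $x_0$ to $x_s=\sigma_g^{-1}v'$, and apply $\sigma_g$ to the route.

Property (R1) is clear. For uniform $v$, the variables $g,x_0,x_s$ are independent and uniform. Since $GL_3$ is transitive on incident pairs, (R2) follows. The route depends only on $(g,x_0,v')$, which gives (R3). The points $x_i$ are obtained from prefix products of affine maps of constant dimension, which gives the complexity bounds. ∎

### 3.3 Sampling

Write $\bar\varphi(S)$ for the mean of φ on $S$, and $\|\cdot\|$ for the $L^2$ norm of a random variable.

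**Lemma 6.** Consider a web over $\mathbb F_q$ with a routing of length $t$, and let $\varphi:V\to[0,1]$.

(a) For a fixed cell $u$ and a uniform hinge $w$ of $u$, $\ \|\bar\varphi(w)-\bar\varphi(u)\|\le q^{-1/2}$.

(b) For a uniform cell $u$ on either side, $\ \|\bar\varphi(u)-\bar\varphi(V)\|\le4tq^{-1/2}$.

(c) Let ψ be a $[0,1]$-valued function on the cells of one side, with mean μ. Let $u$ be a uniform cell of the other side, and let $u'$ denote a random neighbour of $u$. Then $\|\mathbb E_{u'}\psi(u')-\mu\|\le5tq^{-1/2}$.

*Proof.* (a) The $q+1$ subgroups $(N_P\cap N_{P'})\otimes D$ are pairwise complementary in $N_P\otimes D$. Averaging over their cosets therefore gives projections with pairwise orthogonal ranges on the mean-zero functions on $u$. Apply Bessel's inequality.

(b) Route to a uniform $v$. By (a) and (R2), $\|\bar\varphi(u_i)-\bar\varphi(u_{i-1})\|\le2q^{-1/2}$. By (R1) and (R3), $\mathbb E[\bar\varphi(u_t)\mid u_0]=\bar\varphi(V)$. A conditional mean minimizes squared error, so
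$$\|\bar\varphi(u_t)-\bar\varphi(V)\|\le\|\bar\varphi(u_t)-\bar\varphi(u_0)\|\le2tq^{-1/2}.$$
For the other side use $u_{t-1}$, which costs a further $2q^{-1/2}$.

(c) Let $\psi(v,P')$ be the value of ψ on the $P'$-cell of $v$. Let $\varphi(v)$ be its mean over all $P'$ of that side. If $u$ has type $P$, the neighbour average is $\mathbb E_{v\in u}\mathbb E_{P'\sim P}\psi(v,P')$, where $\sim$ denotes incidence.

The incidence matrix $M$ of the projective plane satisfies $MM^\top=qI+J$, where $J$ is the all-ones matrix. So its normalized second singular value is at most $q^{-1/2}$. Replacing the inner average by $\varphi(v)$ therefore costs at most $q^{-1/2}$ in $L^2$. Now apply (b). ∎

## 4. Three covers

A *cover* of a set $X$ is a family of maps $s:[K]\to X$, called *patches*, of common size $K$. Its *redundancy* is $K\cdot\#\text{patches}/|X|$. A *table* assigns $\ell\ge2$ *candidates* $g_{s,1},\dots,g_{s,\ell}\in\{0,1\}^K$ to each patch. Its error with respect to $f:X\to\{0,1\}$ is
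$$\mathrm{err}=\mathbb E_s\min_j\operatorname{dist}(g_{s,j},f\circ s).$$
A decoder queries bits of the table and, for each random string, defines $\ell$ functions $G_1,\dots,G_\ell$ on $X$. It has *loss $(a,b)$* if, for every table and every $f$,
$$\mathbb E\min_j\operatorname{dist}(G_j,f)\le a\cdot\mathrm{err}+b .$$
For a function $g$ defined on part of $X$, let $e(g)$ be its distance from $f$ on its own domain.

**Lemma 7 (composition).** Suppose a cover of $X$ with patch size $K$ has loss $(a_1,b_1)$, and a cover of $[K]$ has loss $(a_2,b_2)$. Then the composed patches form a cover with loss $(a_1a_2,\ a_1b_2+b_1)$. Redundancies and query complexities multiply.

*Proof.* Run the second decoder inside every patch of the first cover, with one shared random string. This defines a table for the first cover with expected error at most $a_2\,\mathrm{err}+b_2$. Run the first decoder on it. ∎

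In the three propositions below, $b\in(0,1/2)$ is arbitrary. Any entry of any patch is computable from its indices in time $\mathrm{poly}(\log N,\log\ell,1/b)$. Each decoder makes nonadaptive queries and has depth polylogarithmic in its stated time bound.

### 4.1 Propagation

**Lemma 8.** Consider a web over $\mathbb F_q$ with a routing of length $t$, and let $A\ge1$. Cover $V\times[A]$ by the sets $u\times[A]$, where $u$ ranges over the cells. This cover has a decoder with loss $(6t,\ 8t\sqrt{\ell/q})$ that makes $O(t\ell q)$ queries.

*Proof.* To compute $G_j(v,a)$, route to $v$. For each $i$, draw a sample $S_i$ of $q$ uniform points of $w_i\times[A]$. Consider chains $g_0,\dots,g_t$ in which $g_i$ is a candidate of $u_i$, and $g_0$ is the $j$th candidate of $u_0$. Find a chain minimizing
$$\mathrm{cost}=\sum_i\operatorname{dist}_{S_i}(g_{i-1},g_i),$$
and output $g_t(v,a)$. A balanced tree of min-plus matrix products does this in small depth.

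Let $(v,a)$ be uniform. Let $\Delta_i$ be the maximum of $|\operatorname{dist}_{S_i}(g,f)-e(g)|$ over the $2\ell$ candidates of $u_{i-1}$ and $u_i$. By (R2) and Lemma 6(a), $\mathbb E\Delta_i^2\le2\ell\cdot2/q$. Let $e_i$ be the least error of a candidate of $u_i$. Since $u_i$ is uniform on its side, $\mathbb Ee_i\le2\,\mathrm{err}$.

Take $j$ to index a best candidate of $u_0$. By (R1), $j$ does not depend on the input. The chain of best candidates has cost at most $\sum_i(e_{i-1}+e_i+2\Delta_i)$. By the triangle inequality, every chain satisfies $e(g_t)\le e_0+\mathrm{cost}+2\sum_i\Delta_i$. So the chosen chain has
$$e(g_t)\le e_0+\sum_i(e_{i-1}+e_i+4\Delta_i).$$
By (R3), the output is wrong with probability $\mathbb E\,e(g_t)$. Taking expectations gives the claim. ∎

To cover $[N]$ using the main web, we pad as follows. If $N<q^{337}$, use the single patch $[N]$, which has loss $(1,0)$. Otherwise take $n\ge1$ maximal with $|V|\le N$, and put $A=\lceil N/|V|\rceil\le q^{81}$. Identify $[N]$ with a subset of $V\times[A]$, and let the remaining points be copies of the first message position. This at most doubles the loss and the redundancy. Always $t=O(\log N)$.

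Lemma 8, with $q$ a sufficiently large power of two of order $\ell(\log N/b)^2$, now gives the following.

**Proposition 9.** $[N]$ has a cover with loss $(O(\log N),b)$ whose patch size, redundancy and decoding time are $\mathrm{poly}(\ell\log N/b)$.

### 4.2 Redundancy independent of N

**Proposition 10.** $[N]$ has a cover with redundancy $\mathrm{poly}(\ell/b)$ and loss $(\mathrm{poly}(\ell/b),b)$. Its patch size and decoding time are $\mathrm{poly}(\ell\log N/b)$. The decoder makes $\log N\cdot\mathrm{poly}(\ell\log\log N/b)$ queries.

*Proof.* By Lemmas 5 and 8, a flat web over $\mathbb F_p$ has loss $(c_0,c_0\sqrt{\ell/p})$ for an absolute constant $c_0\ge1$. Put
$$\tau=\frac b{1000\ell},\qquad\eta=\frac{\tau b}{80c_0}.$$
Let $p$ be the least power of two with $p\ge\ell/\eta^2$. Let $q$ be the least power of $p$ with $q\ge(\ell\log N/b)^C$, for a large absolute constant $C$. We work with the main web over $\mathbb F_q$ and prove loss $(1/\eta,b)$ on $V\times[A]$. Halving $b$ then accounts for the padding.

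**The cover.** The patches are the sets $\text{block}\times[A]$, taken only over types $B$ that are defined over $\mathbb F_p$. There are $2(p^2+p+1)$ such types, so the redundancy is $\mathrm{poly}(\ell/b)$.

Fix $f$ and a table. We may assume $\mathrm{err}\le\eta$, since otherwise the claimed bound is trivial. Call a function $g$ *accurate* if $e(g)\le\tau$.

**Step 1: lists on cells.** A cell $u$ of type $P$ is a copy of
$$(N_P\otimes\mathfrak s)^4\ \cong\ \mathfrak s(\mathbb F_p)\otimes_{\mathbb F_p}N_P^4 .$$
So $u$ is itself a flat web over $\mathbb F_p$, through the *second* tensor factor. Each type-$B$ cell of this flat web lies in a $B$-block. Restricting the candidates of that block gives a table for the flat web.

Let $\Lambda(u)$ be the random list of $\ell$ functions on $u\times[A]$ that Lemma 8 produces from this table. Its distribution depends only on $u$. Evaluating one of its members at one point costs $O(\ell p)$ queries.

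Fix a best candidate for each block. Let $\varphi(v)$ be the probability, over $B$ and $a\in[A]$, that the best candidate of the $B$-block of $v$ is wrong at $(v,a)$. Then $\bar\varphi(V)\le\eta$, and the table on $u$ has error at most $\bar\varphi(u)$.

Call $u$ *sound* if $\bar\varphi(u)\le2\eta$. By Lemma 6(b), on each side
$$\Pr[u\text{ is not sound}]\le16t^2/(q\eta^2).\tag2$$
For sound $u$, the least error in $\Lambda(u)$ has mean at most $3c_0\eta\le\tau b/20$. Hence
$$\Pr[\Lambda(u)\text{ has no accurate member}]\le b/20.\tag3$$

**Step 2: a rarely occupied range of errors.** Consider the $20\ell$ disjoint intervals
$$I_\theta=(\theta-6\tau,\ \theta+12\tau],\qquad\theta=18\tau i,\quad1\le i\le20\ell .$$
The errors of the members of a list lie in at most $\ell$ of these intervals. So we can fix θ such that, for a uniform cell $u$, the list $\Lambda(u)$ has a member with error in $I_\theta$ with probability at most $1/20$. On each side this probability is at most $1/10$. Note that $\tau\le\theta\le b/2$. The decoder does not need to know θ.

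Call a list *bad* if it has no accurate member, or has a member with error in $I_\theta$. Let $\psi(u)=\Pr[\Lambda(u)\text{ is bad}]$. By (2) and (3), ψ has mean at most $1/5$ on each side. Lemma 6(c) gives, on each side,
$$\Pr_u\big[\mathbb E_{u'}\psi(u')>1/4\big]\le10^4t^2/q.\tag4$$

**Step 3: the decoder.** Take $m=\Theta(\log(t/b))$ and $m'=\Theta(\tau^{-2}\log(t\ell/b))$, with large constants. To compute $G_j(v,a)$, do the following.

1. Route to $v$. Let $\mathcal C_0$ be one draw of $\Lambda(u_0)$. For $i\ge1$, let $\mathcal C_i$ be the union of $m$ independent draws of $\Lambda(u_i)$.
2. For each $i\ge1$, draw $m$ independent *voters*. A voter is a uniform hinge of $u_i$, together with a fresh list $\Lambda(u')$ on the other cell $u'$ of that hinge.
3. For each route hinge and voter hinge $w$, sample $m'$ uniform points of $w\times[A]$. Two functions on opposite sides of $w$ are *linked* if their distance on this sample is at most $4\tau$.
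4. For $i\ge1$, a member of $\mathcal C_i$ *survives* if, for more than half of the voters of $u_i$, it is linked to some member of the voter's list.
5. Find a chain $g_0,\dots,g_t$ in which $g_0$ is the $j$th member of $\mathcal C_0$, each later $g_i$ is a survivor in $\mathcal C_i$, and consecutive functions are linked. Output $g_t(v,a)$. If there is no chain, output 0.

This makes $O(tm^2m'\ell^2p)$ queries, which is within the claimed bound. The chain is found in small depth by a balanced tree of Boolean matrix products.

**Step 4: correctness.** Let $(v,a)$ be uniform. We claim that, with probability at least $1-b/2$, all of the following hold.

- (i) Every $\mathcal C_i$ has an accurate member.
- (ii) For every $i\ge1$, fewer than half of the voters of $u_i$ have bad lists.
- (iii) For every sample $S$ and every function $g$ compared on it, $|\operatorname{dist}_S(g,f)-e(g)|\le\tau$.

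By (2) and (3), event (i) fails with probability at most $b/20+t\,20^{-m}+O(t^3/(q\eta^2))$. By (4) and Hoeffding's inequality, (ii) fails with probability at most $te^{-m/8}+O(t^3/q)$.

For (iii), every hinge used is uniform among all hinges. Given either of its cells, it is therefore uniform in that cell and independent of the lists drawn there. By Lemma 6(a) and Hoeffding's inequality, each of the $O(tm^2\ell)$ estimates fails with probability at most $4/(q\tau^2)+2e^{-m'\tau^2/2}$. The choices of $m$, $m'$ and $q$ prove the claim.

Assume (i)–(iii). By (iii), accurate functions on opposite sides of a hinge are linked, and the errors of linked functions differ by at most $6\tau$. Together with (ii), this has two consequences.

- Every accurate member of $\mathcal C_i$ survives.
- No function with error in $(\theta,\theta+6\tau]$ survives. Such a function can be linked only to functions with error in $I_\theta$, and those occur only in bad lists.

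Let $j$ index an accurate member of $\mathcal C_0$. This choice does not depend on the input. A chain exists, namely a chain of accurate functions. Along *any* chain the error starts at most θ, grows by at most $6\tau$ per step, and never enters $(\theta,\theta+6\tau]$. So $e(g_t)\le\theta\le b/2$. By (R3), the output is wrong with probability at most $b/2+b/2=b$. ∎

### 4.3 Patches of polylogarithmic size

**Proposition 11.** $[N]$ has a cover with loss $(O(\log N),b)$ and patch size $\mathrm{poly}(\log N,\log\ell,1/b)$. Its redundancy and decoding time are $\mathrm{poly}(N\ell/b)$.

*Proof.* Pad the domain to $\{0,1\}^h$, which at most doubles the loss. Use Fact B with $\zeta=b/(8(h+1))$ and $\beta=\zeta/\ell^2$. There is one patch for each level $i\in\{0,\dots,h\}$, each $x\in\{0,1\}^h$ and each seed $z$. It is the sequence $\mathrm{Samp}(z)$, with the first $i$ bits of every point replaced by those of $x$.

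The decoder draws an independent pair $(x_i,z_i)$ for each level. For a prefix σ of length $i$, let $s_\sigma$ be the patch $(i,x,z_i)$, where $x$ is $x_i$ with its prefix replaced by σ. This patch samples the subcube with prefix σ.

Working upward from the leaves, we define $\ell$ functions $G_{\sigma,j}$ on each subcube. At a leaf, the *options* are the two constant functions. At an internal node they are the $\ell^2$ concatenations $(G_{\sigma0,j_0},G_{\sigma1,j_1})$. Let $G_{\sigma,j}$ be an option closest on $s_\sigma$ to the $j$th candidate of $s_\sigma$. The output is the list at the root.

Let $\Delta_\sigma$ be the maximum of $|\operatorname{dist}_{s_\sigma}(g,f)-e(g)|$ over the options $g$. The options do not depend on $z_i$, so $\mathbb E\Delta_\sigma\le\zeta+\ell^2\beta=2\zeta$. Let $j$ index a best candidate of $s_\sigma$, and let $\eta_\sigma$ be its error. The triangle inequality on $s_\sigma$ gives
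$$e(G_{\sigma,j})\le\min_{\text{options }g}e(g)+2\eta_\sigma+2\Delta_\sigma .$$
The minimum is zero at a leaf. At an internal node it is the average of the least errors at the two children.

For uniform σ of length $i$, the patch $s_\sigma$ is uniform in level $i$. Averaging over σ and summing over levels, the expected least error at the root is at most $2(h+1)\,\mathrm{err}+4(h+1)\zeta$. The last term equals $b/2$. ∎

## 5. Proof of Theorem 1

The next lemma is a weighted version of the reduction in [GI].

**Lemma 12.** For $\varepsilon,\gamma\in(0,1/2)$, strings $Z_1,\dots,Z_M\in\{0,1\}^K$ can be encoded by a binary linear code with the following properties.

- Its length is a power of two, at most $MK\,\mathrm{poly}(1/(\varepsilon\gamma))$.
- Its encoding time is $\mathrm{poly}(\log M,K,1/\gamma,\log(1/\varepsilon))$.
- Given $i$ and a word with agreement at least $1/2+\varepsilon$, one can compute a list of at most $4/\varepsilon^2$ strings. This list contains $Z_i$ for all but a γ fraction of $i$.
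- Computing a list takes $\mathrm{poly}(K/(\varepsilon\gamma))$ nonadaptive queries, time $\mathrm{poly}(K\log M/(\varepsilon\gamma))$, and depth polylogarithmic in that time.

*Proof.* After padding and replacing γ by $\gamma/4$, we may assume $M$ is a power of four. Put $\alpha=\varepsilon^2$. Use Fact A with $\lambda^2=\alpha\gamma^2/512$. Use Fact B on $[d]$ with $\zeta=\gamma/8$ and $\beta=\alpha/8$.

For each $v\in[M]$ and seed $z$, put $i_j=\pi_{\mathrm{Samp}(z)_j}(v)$ for $j\le k$. Encode the tuple $(Z_{i_1},\dots,Z_{i_k})$ by Fact C. The codeword is the concatenation of these segments. Its length and encoding time are as claimed.

In each received segment, find all tuples whose codewords have correlation $c=1-2\operatorname{dist}\ge\varepsilon$ with the segment. Give each such tuple weight $c^2$, and give all other tuples weight zero.

The total weight $S$ in a segment is at most 2. Indeed, view the codewords as $\pm1$ vectors χ with the normalized inner product. Their pairwise inner products are at most $\varepsilon^2/2$. By Cauchy–Schwarz,
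$$S^2\le\Big\|\sum c\chi\Big\|^2\le S+\frac{\varepsilon^2}2\Big(\sum c\Big)^2\le S+\frac{S^2}2 .$$
Let $\omega(v,z)\in[0,1]$ be the weight of the true tuple. The true tuple has mean correlation at least $2\varepsilon$, so $\mathbb E\omega\ge\varepsilon\,\mathbb E[c\,1_{c\ge\varepsilon}]\ge\alpha$.

Given $i$, each pair $(z,j)$ determines a unique $v$ with $i_j=i$. Let $W_i(Z)$ be the average over $(z,j)$ of the total weight, in segment $(v,z)$, of the tuples whose $j$th entry is $Z$. Output all $Z$ with $W_i(Z)\ge\alpha/2$. Since $\sum_ZW_i(Z)\le2$, there are at most $4/\alpha$ of them.

Suppose the set $U$ of indices whose lists miss the true string has density $\mu>\gamma$. By the definition of $U$,
$$\mathbb E_{v,z,j}\big[\omega(v,z)1_{i_j\in U}\big]\le\mu\alpha/2 .$$
By Facts A and B, outside an event of probability $\alpha/4$ over $(v,z)$, the fraction of $j$ with $i_j\in U$ is at least $\mu-\gamma/4\ge3\mu/4$. So the same expectation is at least $(3\alpha/4)(3\mu/4)>\mu\alpha/2$. This is a contradiction. ∎

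**Proof of Theorem 1.** Put $\ell=\lfloor4/\varepsilon^2\rfloor$. Take a cover of $[N]$ with loss $(a_1,\delta/12)$ and patch size $K_1$. Compose it with a cover of $[K_1]$ with loss $(a_2,\delta/(12a_1))$ and patch size $K_2$. Encode the restrictions of $f$ to the composed patches by Lemma 12, with $\gamma=\delta/(12a_1a_2)$.

A received word then defines a table of error at most γ. By Lemma 7, $\mathbb E\min_j\operatorname{dist}(G_j,f)\le\delta/4$. Markov's inequality gives the decoding guarantee. It remains to choose the two covers.

*Case $\varepsilon\delta\ge1/\log N$.* Use Proposition 10 twice. Then $a_1$, $a_2$, $1/\gamma$ and both redundancies are $\mathrm{poly}(1/(\varepsilon\delta))$, which gives the block length.

We have $K_1=\mathrm{polylog}\,N$. So $K_2$, and the query complexities of the second cover and of Lemma 12, are $\mathrm{poly}(\log\log N/(\varepsilon\delta))$. Multiplying by the query complexity of the first cover gives item 3. All running times are polylog $N$.

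*Case $\varepsilon\delta<1/\log N$.* Use Proposition 9 and then Proposition 11. Since $\log N<1/(\varepsilon\delta)$, the size $K_1$, both redundancies, $1/\gamma$ and the decoding time are $\mathrm{poly}(1/(\varepsilon\delta))$.

Moreover $a_1=O(\log N)$ and $a_2=O(\log(1/(\varepsilon\delta)))$. So $K_2$ and $1/\gamma$ are $\mathrm{poly}(\log N,\log(1/\varepsilon),1/\delta)$. Lemma 12 then gives item 4.

In both cases the decoder composes three nonadaptive algorithms, so their depths add. The samplers have inputs of $O(\log(\log N/(\varepsilon\delta)))$ bits and can be tabulated when the circuit is built. This gives item 5. ∎

## 6. Reaching capacity

We first arrange, at small cost in rate, for almost every block to have a short list containing its exact contents. We then decode from these lists by linear programming. In this section constants may depend on $R,\gamma,\delta,\ell$, and $N\to\infty$.

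### 6.1 Lists on blocks

We use the following form of [AEL], which we call *spreading*. Encode $M$ strings by a $(\rho+\zeta,\ell,L)$-list recoverable code of length $n_0$. Take an expander from Fact A with $d\le\zeta n_0/2$. Pad each codeword to a length divisible by $d$, and cut it into $d$ equal pieces. The new symbol at position $(v,j)$ consists of the $j$th symbol of the $i$th piece of codeword $\pi_i(v)$, for all $i\le d$.

Suppose lists of size $\ell$ on the new symbols have error fraction at most ρ. By Fact A, all but a $4\lambda^2/\zeta^2$ fraction of the padded codewords have error fraction at most $\rho+\zeta/2$. After the padding is removed, their error fraction is at most $\rho+\zeta$. Each corresponding string therefore lies in a list of size $L$ that is computed with $n_0$ queries.

Put $\kappa=\gamma/100$. By Fact D, choose three code families in this order:

- $C_1$ has rate at least $R+\gamma/2$ and is $(1-R-3\gamma/4,\ell,\ell_1)$-list recoverable;
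- $C_2$ has rate at least $1-2\kappa$ and is $(\kappa,\ell_1,\ell_2)$-list recoverable;
- $C_3$ has rate at least $1-2\kappa$ and is $(\kappa,\ell_2,\ell_3)$-list recoverable.

Take the main web with $q=\Theta(\log^3N)$, and choose $n$ so that $q\le N/|V|<q^{82}$. Let $A$ be the least multiple of the symbol length of $C_3$ with $|V|A\ge N$. After $o(N)$ bits of padding, the message is a function $f:V\times[A]\to\{0,1\}$.

We use only the blocks of types $B_1,\dots,B_8$. Each holds $K=q^{64}A$ bits. The encoding has three steps.

1. Take $C_3$ with message length $K$. Pad the contents of each block with zeros to the length of $C_3$, and compute its syndrome with respect to $C_3$. The syndrome has at most $3\kappa K$ bits. Pad it to at least $A$ bits. The *items* are these syndromes and the strings $f(v,\cdot)$.
2. Take $\lambda_2=q^{-65}$, with degree $d_2$. Pack the items, without splitting any, into strings of $(Kd_2)^2$ bits. Spread these strings using $C_2$, with $\rho=\zeta=\kappa/2$.
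3. Regard each resulting symbol as a string of $\Theta(d_2)$ bits. Spread these strings using $C_1$, with $\rho=1-R-\gamma$, $\zeta=\gamma/4$, and a constant $\lambda_1$ such that $4\lambda_1^2/\zeta^2\le\kappa/4$.

All padding, including padding the numbers of strings to perfect squares, costs a factor $1+o(1)$. So the rate is at least
$$(R+\gamma/2)\,\frac{1-2\kappa}{1+24\kappa}-o(1)\ \ge\ R .$$
The alphabet is constant, the code is linear, and the encoding time is polylog $N$.

Undoing steps 3 and 2 gives lists of size $\ell_2$ that contain the truth for all but an $O(q^{-130})$ fraction of the packed strings. Every item has at least $A$ bits, so only $O(q^{-130}|V|)$ items are missed.

For a given block, go through the candidates for its syndrome. For each one, choose a word with that syndrome, subtract it from the lists for the block's symbols, and list recover $C_3$. This produces at most $\ell'=\ell_2\ell_3$ candidates for the block, using $q^{O(1)}$ queries with an absolute exponent. We pad the list to size $\ell'$.

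The truth is among these candidates unless an item of the block was missed. So in each of the eight partitions, it is missing for only an $O(q^{-66})$ fraction of the blocks.

### 6.2 Decoding by linear programming

Using the basis $b_1,\dots,b_8$ in the second tensor factor, identify a cell $u$ of type $P$ with $Z^8$, where $Z=N_P^4$. A *line in direction $k$* is obtained by varying only the $k$th coordinate. It lies in a $B_k$-block, and so inherits $\ell'$ candidates.

Call $h:u\times[A]\to[0,1]$ *feasible* if its restriction to every line is a convex combination of that line's candidates. For a multiset $S$ in $u$, let $e_S(h)$ be the mean of $|h-f|$ on $S\times[A]$. Since $f$ is Boolean, $e_S$ is an affine function of $h$.

**Lemma 13.** For each product of multisets $S=S_1\times\dots\times S_8$ in $u$, there is a number $\Delta(u,S)$ such that
$$|e_S(h)-e_u(h)|\le\Delta(u,S)\quad\text{for every feasible }h .$$
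These numbers satisfy:

(a) if $S$ is a uniform hinge of $u$, then $\mathbb E\Delta\le8\sqrt{\ell'/q}$;

(b) if $S_1=Z$ and $S_2,\dots,S_8$ are independent uniform samples of size $m$, then $\mathbb E\Delta\le7\sqrt{\ell'/m}$.

*Proof.* Put $H_k=Z^k\times S_{k+1}\times\dots\times S_8$, so that $H_0=S$ and $H_8=u$. For a line $J$ in direction $k$, let $J'$ be its part with $k$th coordinate in $S_k$, counted with multiplicity. Let $\Delta_k$ be the average, over the direction-$k$ lines $J$ of $H_k$, of
$$\max_{g\text{ a candidate of }J}|e_{J'}(g)-e_J(g)| .$$
Because error is affine, every feasible $h$ satisfies $|e_{H_{k-1}}(h)-e_{H_k}(h)|\le\Delta_k$. Put $\Delta=\sum_k\Delta_k$.

In case (a), $S_k=y_k+(N_P\cap N_{P'})^4$, where $P'$ is a uniform incident type and the $y_k$ are independent and uniform in $Z$. A random direction-$k$ line of $H_k$ is therefore independent of $S_k$. By the proof of Lemma 6(a), each candidate's deviation has second moment at most $1/q$. Hence $\mathbb E\Delta_k\le\sqrt{\ell'/q}$.

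In case (b), $\Delta_1=0$. For $k\ge2$ the same argument applies with second moment at most $1/m$. ∎

**Proof of Theorem 3.** Let $m=\lceil10^4\ell'/\delta^2\rceil$. The random string fixes $u_0$ and a grid $S$ in $u_0$ as in Lemma 13(b). An index in the output list is a choice of one candidate on each of the $m^7$ direction-1 lines of $S$. So the list size is the constant $(\ell')^{m^7}$.

On input $(v,a)$, route to $v$ and compute the candidates of every block that meets the route. Find feasible functions $h_0,\dots,h_t$ on $u_0,\dots,u_t$ such that

- $h_0$ agrees with the chosen candidates on $S\times[A]$, and
- $h_{i-1}=h_i$ on $w_i\times[A]$ for every $i$.

This is a linear program of size polylog $N$. We solve it deterministically, so the solution depends on the input only through the route. Output $h_t(v,a)$ rounded to a bit, or 0 if there is no solution. The number of queries is $q^{O(1)}$, with an absolute exponent.

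Let $(v,a)$ be uniform. Each $u_i$ is uniform on its side and has $q^{64}$ points. So with probability $1-O(tq^{64}q^{-66})=1-o(1)$, every block meeting the route has the truth among its candidates.

Consider the list index that selects true candidates on $S$ wherever they exist. It does not depend on the input. On the event just described, $f$ itself solves the program. Every solution has $e_S(h_0)=0$, so Lemma 13 gives
$$e_{u_t}(h_t)\le\Delta(u_0,S)+\sum_{i=1}^t\big(\Delta(u_{i-1},w_i)+\Delta(u_i,w_i)\big).$$
Rounding at most doubles the error. By (R2) and (R3), the output is wrong with probability at most
$$14\sqrt{\ell'/m}+32t\sqrt{\ell'/q}+o(1)\le0.14\,\delta+o(1).$$
After the padding is removed, this is still below $\delta/4$ for large $N$. Markov's inequality completes the proof. ∎

**Proof of Corollary 4.** (a) First encode by Fact E with rate $1-\gamma/2$. Then encode by Theorem 3 with rate $R+\gamma/2$, gap $\gamma/2$, and δ below the decoding radius of the first code. The overall rate is at least $R$. Run the local decoder of Fact E on each $G_j$.

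Each nearby message is represented by some $G_j$ with probability at least $3/4$, and each $G_j$ represents at most one message. So there are at most $4L/3$ nearby messages. With $O(\log L)$ independent repetitions, all of them are represented at once with probability at least $3/4$.

(b) Take Theorem 3 with $R=\gamma=\varepsilon/2$. Concatenate with a constant-size binary linear code of rate $\Omega(\varepsilon^2)$ whose list size $\ell$ at radius $(1-\varepsilon)/2$ depends only on ε. Such codes exist in every dimension by the argument of [ZP]. If the total agreement is at least $1/2+\varepsilon$, then at least an ε fraction of the inner blocks lie within that radius. The inner lists thus have error fraction at most $1-\varepsilon$, as Theorem 3 requires. ∎
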